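\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}

\newcommand{\BR}{\mathbb R}
\newcommand{\BE}{\mathbb E}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CY}{\mathcal Y}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\bX}{\overline X}
\newcommand{\br}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Random Surfaces and Counting Simple Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
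For a random Belyi surface of genus $g$ and for every $t>0$, we compute the exponential growth rate, as $g\to\infty$, of the number of simple closed geodesics of length at most $t(2g-2)$. The rate is the Legendre transform of an elementary function. It interpolates between Huber's exponential law and Mirzakhani's polynomial law.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an orientable hyperbolic surface of finite area and let $N_X(L)$ be the number of unoriented simple closed geodesics in $X$ of length at most $L$. When $X$ is closed of genus $g$, Mirzakhani \cite{M08} proved that $N_X(L)$ is asymptotic to a multiple of $L^{6g-6}$. She extended this law to curves of any fixed type \cite{M16}, and Rafi and Souto \cite{RS} extended it to orbits of filling currents. In these theorems the surface is fixed, and nothing is said about how large $L$ has to be in terms of $g$.

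At shorter lengths the picture is different. On a random surface of large genus nearly all short closed geodesics are simple \cite{WX}, so that $N_X(L)$ first grows exponentially, as in Huber's prime geodesic theorem. The passage from one law to the other takes place when $L$ is proportional to $g$. We determine the growth of $N_X(L)$ throughout this range for random Belyi surfaces.

Take $n$ black and $n$ white copies of an ideal triangle with sides $1,2,3$, and let $\sigma_1,\sigma_2,\sigma_3$ be independent uniform permutations of $\{1,\dots,n\}$. Glue side $i$ of the $j$-th black triangle, by the identity, to side $i$ of the $\sigma_i(j)$-th white triangle. The result $X_n$ is a uniformly random degree $n$ cover of the thrice punctured sphere, and $\chi(X_n)=-n$. Filling in the punctures we get a closed Riemann surface $\bX_n$, which we endow with its own hyperbolic metric. This is the two-colored version of the model of Brooks and Makover \cite{BM}. With high probability, meaning with probability tending to $1$, the surface $\bX_n$ is connected and $|\chi(\bX_n)|=n-o(n)$.

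For $0<s\le 1$ and $t>0$ set
\[
D(s)=\frac{\sin\pi s-\pi s\cos\pi s}{\pi}
\qquad\text{and}\qquad
S(t)=\min_{0<s\le1}\big(st-\log D(s)\big).
\]
By a \emph{multicurve} we mean a union of disjoint simple closed geodesics with positive integer weights.

\begin{main}
Let $Y_n$ be either $X_n$ or $\bX_n$. For every $t>0$ we have
\[
\lim_{n\to\infty}\frac{\log N_{Y_n}\big(t\,|\chi(Y_n)|\big)}{|\chi(Y_n)|}=S(t)
\]
in probability. The same holds if one counts multicurves instead of simple closed geodesics.
\end{main}

Both classical laws are visible in $S$. Write $L=t|\chi|$. As $t\to0$ we have $S(t)=t-\frac{t^2}{2\pi^2}+O(t^3)$, and as $t\to\infty$ we have $S(t)=3\log\frac{et}3+\log\frac3{\pi^2}+o(1)$. On the exponential scale these two expansions correspond to
\[
e^{L}\cdot e^{-L^2/(2\pi^2|\chi|)}
\qquad\text{and}\qquad
\Big(\frac 3{\pi^2}\Big)^{2g-2}\frac{L^{6g-6}}{(6g-6)!}.
\]

Earlier work treats lengths much smaller or much larger than $g$. Wu and Xue \cite{WX} proved the conjecture of Lipnowski and Wright \cite{LW} that, on Weil--Petersson random surfaces, simple geodesics stop being the majority at length $\sqrt g$. Dozier and Sapir \cite{DS} proved that they are a minority beyond $\sqrt g\log g$ on expander surfaces with systole bounded below. At the other end, the power saving of Eskin, Mirzakhani and Mohammadi \cite{EMM} and the uniform lower bound of He \cite{He} are for fixed topology, and the large genus results of \cite{Agg,DGZZ} concern constants obtained by first letting $L\to\infty$. To our knowledge, the typical growth rate for $L$ proportional to $g$ was not known in any model of random surfaces.

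\subsection*{Poincar\'e series}
The Main Theorem is the Legendre dual of the following statement.

\begin{thm}\label{series}
Let $Y_n$ be either $X_n$ or $\bX_n$. For $0<s<1$ we have
\[
\lim_{n\to\infty}\Big(\sum_\gamma e^{-s\ell(\gamma)}\Big)^{1/|\chi(Y_n)|}=\frac{\pi}{\sin\pi s-\pi s\cos\pi s}
\]
in probability. Here $\gamma$ runs over the simple closed geodesics of $Y_n$, or over its multicurves.
\end{thm}

\subsection*{A sharp trilinear inequality}
We describe where $D(s)$ comes from. A multicurve meets each triangle in a family of disjoint arcs. In \S\ref{sec-form} we attach a Fock space to each side of an ideal triangle, with one tensor factor for each strand crossing that side, and a trilinear form $T_s$ to the triangle. Up to a regularization at the cusps, the sum in Theorem \ref{series} is obtained by contracting $2n$ copies of $T_s$. The heart of the paper is the computation of the norm of this form.

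\begin{thm}\label{norm}
For $0<s<1$, the supremum of $|T_s(\varphi_1,\varphi_2,\varphi_3)|$ over unit vectors is $D(s)^{-1/2}$.
\end{thm}

The lower bound (Proposition \ref{norm-lower}) comes from an explicit M\"obius invariant Markov chain of disjoint geodesics. For the upper bound we line up many copies of an arbitrary test vector along a horocycle. This can only improve the test vector (Lemma \ref{fan}), and at large scales the resulting row reproduces the Markov chain (Lemmas \ref{critical}--\ref{disk}).

We then turn to random covers. Theorem \ref{norm} bounds the expected number of multicurves (Proposition \ref{upper}). Since $T_s$ has a non-negative kernel, the second moment matches the first. Together with concentration of measure and a surgery which makes multicurves connected, this gives the lower bound (Proposition \ref{lower}).

\subsection*{Further comments}
We close with the origin of some of the ideas and the limits of the result.

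\subsection*{1.} Controlling a second moment by the multiplicativity of a norm is an idea of Galanis, \v Stefankovi\v c and Vigoda \cite{GSV}. Multiplicativity for non-negative tensors is due to Zhu, Chen and Hayashi \cite{ZCH}. For a single strand, our operators are versions of those in Mayer's work on the modular surface \cite{Mayer}. The Markov chain in \S\ref{sec-norm} is a relative of the Markovian triangulation of Curien and Werner \cite{CW}.

\subsection*{2.} The function $\sin x-x\cos x$ appears in the effective potential of JT gravity \cite{SSS} and in the asymptotics of the coefficients of Weil--Petersson volumes \cite{Wang}. We guessed the answer from the former, but no Weil--Petersson geometry enters the proof. We expect the Main Theorem to hold for Weil--Petersson random surfaces and for other random covers, but do not prove it. Our second moment argument uses that the black and white triangles are mirror images.

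\subsection*{3.} In the Main Theorem $t$ is fixed while $n\to\infty$. The two expansions above are statements about the function $S$, and we do not claim that the limits can be exchanged.

\section{Curves, covers and tensors}\label{sec-prelim}
This section collects some elementary facts. The letters $c,C$ denote positive constants which may change from line to line.

\subsection*{Normal curves}
The surface $X_n$ has $2n$ triangles, $3n$ edges and $6n$ corners. The \emph{width} of a cusp is the number of corners at it. A \emph{normal arc} is an arc in a triangle cutting off a corner. A \emph{normal multicurve} is an embedded closed $1$-manifold made of normal arcs. It is determined up to isotopy by its \emph{edge weights}, the numbers of times it crosses the edges. We allow peripheral components and give them length $0$. Multicurves correspond to normal multicurves without peripheral components.

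Following a segment of a normal curve, write $\sL=\mat1101$ for each left turn and $\sR=\mat1011$ for each right turn. The product $W$ is the \emph{matrix} of the segment, and $|W|$ denotes the sum of its entries. The matrix of a closed curve $\gamma$ has spectral radius $\lambda(W)=e^{\ell(\gamma)/2}$.

A \emph{run} is a maximal segment turning always the same way, and its length is its number of normal arcs. A run of a non-peripheral component is no longer than the width of the cusp it turns around. Indeed, it keeps its rank among the arcs counted from that cusp, so it would close up if it returned to a corner.

\begin{lem}\label{words}
Let $\gamma$ be a normal multicurve.
\begin{enumerate}
\item If $W_1,\dots,W_k$ are the matrices of disjoint segments of $\gamma$ whose runs have length at most $H$, then $\prod|W_j|\le(H+2)^{2k}e^{\ell(\gamma)/2}$.
\item If $\gamma$ has no peripheral components, then the lengths $r$ of its runs satisfy $\sum\log(1+r)\le\ell(\gamma)$.
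\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ have runs of length at most $H$. Looking at its first run we see that
\begin{equation}\label{ratio}
\text{the coordinates of }W\tbinom11\text{ differ by a factor of at most }H+1.
\end{equation}
Looking at its last run we get $W_{12}\le(H+1)W_{11}$. Thus $|W|\le(H+2)^2W_{11}$. The entry $W_{11}$ is at least $1$, supermultiplicative, and at most $\lambda(W)$. This gives (1). It also gives (2), because $(\sL^a\sR^b)_{11}=1+ab\ge\sqrt{(1+a)(1+b)}$.
\end{proof}

The \emph{shear} of $\gamma$ at an edge is the number of crossings where the turns read $\sL\sR$ minus the number where they read $\sR\sL$. Up to sign, it is the difference between the numbers of arcs at two consecutive corners of a cusp. Hence a multicurve is determined by its shears. By Lemma \ref{words} their absolute values add up to at most $2\ell(\gamma)$. Writing $N^+(L)$ for the number of multicurves of length at most $L$, we get
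\begin{equation}\label{crude}
N^+_{X_n}(L)\le\big(C(1+L/n)\big)^{3n}.
\end{equation}

\subsection*{Typical covers}
An \emph{$h$-horoball} is a horocyclic neighborhood of a cusp with boundary length $h$.

\begin{lem}\label{typical}
Fix $h>0$. With high probability the dual graph of $X_n$ has edge expansion at least some universal $c>0$, there are at most $\log^2n$ cusps, and the $h$-horoballs are embedded and disjoint.
\end{lem}

\begin{proof}
The dual graph is a random lift of the graph with two vertices joined by three edges, so the first claim is the theorem of Amit and Linial \cite{AL}. The cusps are the cycles of the three uniform permutations $\sigma_i^{-1}\sigma_j$ with $i<j$, so their expected number is $O(\log n)$.

Now lift to the Farey tessellation. The $h$-horoballs at $\infty$ and at $a/b$, covering cusps of widths $w$ and $w'$, meet only if $b^2ww'\le h^2$. In that case two non-commuting parabolic deck transformations move some triangle a bounded distance. The dual graph then has a subgraph of bounded size with more edges than vertices. The expected number of such subgraphs is $O(1/n)$.
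\end{proof}

We will also use Maurey's concentration inequality for permutations \cite{Maurey}. If a set $A$ of triples $(\sigma_1,\sigma_2,\sigma_3)$ has probability $p$, then the probability that a random triple differs from every element of $A$ in more than $d$ entries is at most
\begin{equation}\label{maurey}
Cp^{-1}e^{-cd^2/n}.
\end{equation}

\subsection*{Tensors}
Let $V_1,V_2,V_3$ be real Hilbert spaces and let $T\in V_1\otimes V_2\otimes V_3$, viewed as a Hilbert--Schmidt trilinear form. Let $\|T\|$ be the supremum of $|T(v_1,v_2,v_3)|$ over complex unit vectors. Placing a copy of $T$ on every triangle and contracting along the edges we get the number
\[
Z_T(X_n)=\big\langle T^{\otimes n},(\sigma_1\otimes\sigma_2\otimes\sigma_3)T^{\otimes n}\big\rangle,
\]
where $\sigma_i$ permutes the factors of $V_i^{\otimes n}$.

\begin{lem}\label{tensor}
\begin{enumerate}
\item If the $V_i$ are finite dimensional and $T\neq0$, then $\|T\|^{2n}\le\BE Z_T\le n^{O(1)}\|T\|^{2n}$. The upper bound persists if on at most two triangles $T$ is replaced by another fixed tensor.
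\item In general, $\limsup(\BE Z_T)^{1/2n}\le\|T\|$.
\item Suppose that $T$ has non-negative entries $T_{abc}$ in orthonormal bases, and that $U_{abc}$ are trilinear forms of norm at most $1$ on Hilbert spaces $E_a\times E'_b\times E''_c$. Then $\sum T_{abc}U_{abc}$ has norm at most $\|T\|$ on $\bigoplus E_a\times\bigoplus E'_b\times\bigoplus E''_c$. In particular $\|T\otimes T\|\le\|T\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\BE Z_T=\|PT^{\otimes n}\|_2^2$, where $P$ is the product of the three projections onto symmetric tensors. Each of these is the average of the projections onto $v^{\otimes n}$, over complex unit vectors $v$, multiplied by $\dim\operatorname{Sym}^nV_i=n^{O(1)}$. This gives the upper bound in (1), and testing against $v_1^{\otimes n}\otimes v_2^{\otimes n}\otimes v_3^{\otimes n}$ gives the lower bound. If some factors are replaced, use Cauchy--Schwarz and symmetrize only over the remaining ones, which can only increase the norm.

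For (2) write $T=T_0+T_1$, where $T_0$ is a finite dimensional compression and $\|T_1\|_2\le\epsilon$. The same argument gives $\|PT^{\otimes n}\|_2\le n^{O(1)}\sum_j\binom nj\|T\|^{n-j}\epsilon^j$. For (3), bound the value at $(u_a),(v_b),(w_c)$ by $\sum T_{abc}\|u_a\|\|v_b\|\|w_c\|$.
\end{proof}

\section{The triangle form}\label{sec-form}
From now on $s\in(0,1)$ is fixed and $D=D(s)$. Set
\[
F(z)=\sum_{j\ge0}\frac{\Gamma(2s)\,z^j}{j!\,\Gamma(2s+j)},\qquad
d\mu(\zeta)=\frac{\zeta^{2s-1}d\zeta}{\Gamma(2s)}\quad\text{on }(0,\infty).
\]
Weber's second exponential integral \cite[\S13.31]{Watson} reads
\begin{equation}\label{weber}
\int e^{-\rho\zeta}F(a\zeta)F(b\zeta)\,d\mu(\zeta)=\rho^{-2s}e^{(a+b)/\rho}F(ab/\rho^2).
\end{equation}

\subsection*{Arrows}
A strand with endpoints $x,y$ in the circle $\BR\cup\{\infty\}$ should have weight $|x-y|^{-2s}$. To get positivity in an orthonormal basis, we decorate the endpoints with tangent vectors.

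An \emph{arrow} is an invertible real matrix $\alpha$ with columns $u,v$. It sits at the point $[u]$ of the circle, and points in the positive or negative direction according to the sign of $v\wedge u$. For two arrows at distinct points we set $\kappa(\alpha,\alpha')=0$ if they have the same direction. Otherwise, with $d=u\wedge u'$, we set
\[
\kappa(\alpha,\alpha')=|d|^{-2s}\exp\Big(\frac{v\wedge u'+u\wedge v'}{d}\Big)\,
F\Big(\frac{|u\wedge v|\,|u'\wedge v'|}{d^2}\Big).
\]
This kernel is symmetric and invariant under matrices of determinant $\pm1$. Write $(x,\tau)$ for the arrow with $u=\binom x1$ and $v=\binom\tau0$. As far as $\kappa$ is concerned, every arrow at $x$ is a positive multiple of one of these. For $\tau\tau'<0$ we have
\begin{equation}\label{kappa}
\kappa\big((x,\tau),(x',\tau')\big)=|x-x'|^{-2s}\,e^{\frac{\tau-\tau'}{x-x'}}\,F\Big(\frac{|\tau\tau'|}{(x-x')^2}\Big).
\end{equation}

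Let $I$ be an open interval of the circle and $\iota$ the reflection fixing its endpoints. For arrows in $I$ set $\langle\alpha,\beta\rangle=\kappa(\alpha,\iota\beta)$. If $I=(0,\infty)$, then by \eqref{weber} the map
\[
(x,\tau)\longmapsto e^{-x\zeta}F(\tau\zeta)\in L^2(\mu),\qquad\tau>0,
\]
preserves inner products. Its image spans a dense subspace, as one sees by letting $\tau\to0$. The map $x\mapsto1/x$ takes care of the arrows with $\tau<0$. So the arrows in $I$ span a Hilbert space
\[
\CH_I\cong L^2(\mu)\oplus L^2(\mu),
\]
with one summand for each endpoint of $I$, namely the endpoint the arrows point to. Isometries of the hyperbolic plane act unitarily between these spaces.

\subsection*{One strand}
A matrix $W\in\mathrm{SL}_2(\BR)$ with non-negative entries acts on the positive arrows in $(0,\infty)$. Denote the resulting operator on $L^2(\mu)$ by $\pi(W)$. Diagonal matrices act by unitary dilations, and $\pi\mat1a01$ is multiplication by $e^{-a\zeta}$. By \eqref{weber}, the operator $\pi\mat10a1$ has integral kernel
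\begin{equation}\label{bessel}
a^{-2s}e^{-(\zeta+\zeta')/a}F(\zeta\zeta'/a^2).
\end{equation}
For $y$ in the positive quadrant put $e_y=y_2^{-2s}e^{-\zeta y_1/y_2}$. Then
\[
\pi(W)e_y=e_{Wy},\qquad\langle e_y,e_{y'}\rangle=(y_1y_2'+y_2y_1')^{-2s}.
\]
Exchanging the coordinates of $y$ therefore defines a unitary operator conjugating $\pi\mat1a01$ to $\pi\mat10a1$. We record three consequences.
\begin{itemize}
\item Every $\pi(W)$ is a contraction preserving non-negative functions. Both $\pi(\sL)$ and $\pi(\sR)$ are unitarily equivalent to multiplication by $e^{-\zeta}$.
\item Positive combinations of arrows are dense among the non-negative functions. Indeed, for $f\ge0$ the function $\pi\mat10a1f$ is an integral of arrows by \eqref{bessel}, and it tends to $f$ as $a\to0$.
\item If all entries of $W$ are positive, then $\pi(W)$ is of trace class and
\begin{equation}\label{trace}
\tr\pi(W)=\lambda(W)^{-2s}\big/\big(1-\lambda(W)^{-2}\big).
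\end{equation}
Indeed, in the variable $z=(y_1-y_2)/(y_1+y_2)$ our space is the space of holomorphic functions on the disk with reproducing kernel $(1-z\bar z')^{-2s}$. The adjoint of $\pi(W)$ is a weighted composition operator whose symbol maps the closed disk into its interior, and \eqref{trace} is the usual fixed point formula \cite{Ruelle}.
\end{itemize}

\subsection*{Many strands}
A \emph{word} in $I$ is a finite sequence of arrows in $I$. We think of its entries as listed in the positive direction along $I$, whatever their actual positions, so a reflection reverses the list. Words span the Fock space $\CF_I=\bigoplus_{k\ge0}\CH_I^{\otimes k}$. The empty word is denoted by $\Omega$.

Given words $\omega_1,\dots,\omega_m$ in disjoint cyclically ordered intervals, set
\[
\br{\omega_1,\dots,\omega_m}=\sum\prod_{\text{pairs}}\kappa(\alpha,\beta).
\]
The sum is over the non-crossing pairings of the concatenated list in which no pair lies inside a single word. For example, the inner product of $\CF_I$ is $\br{\omega,\iota\omega'}$. The \emph{triangle form} is
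\[
T=T_s=\br{\cdot,\cdot,\cdot}
\]
for the three intervals cut off by the sides of an ideal triangle.

For words in adjacent intervals $I$ and $I'$, define $\omega*\omega'$ as follows. For each $j\ge0$, pair the last $j$ arrows of $\omega$ with the first $j$ arrows of $\omega'$ in a nested way, multiply the remaining word by the product of the $\kappa$'s, and sum over $j$. The result lies in the Fock space of the joined interval, and
\[
\br{\dots,\omega,\omega',\dots}=\br{\dots,\omega*\omega',\dots}.
\]

Three words admit at most one pairing. To write $T$ explicitly, identify each of the three intervals with $(0,\infty)$ so that the opposite vertex goes to $-1$. There are two ways to do this, one for each summand of $\CH_I$. Then $T$ contracts each pair of tensor factors at a corner by means of the operator
\begin{equation}\label{corner}
\pi(\sL)\oplus\pi(\sR),
\end{equation}
where the first summand consists of the arrows pointing to the vertex of the corner. One checks this on the triangle with vertices $0,1,\infty$.

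In particular $T$ has a non-negative kernel, so its norm can be computed on non-negative functions. When copies of $T$ are contracted over $X_n$, the lengths of the words are the edge weights of a normal multicurve, and the arrows co-orient its components. A component with matrix $W$ formally contributes $\tr\pi(W)+\tr\pi(W')$, where $W'$ is $W$ with $\sL$ and $\sR$ exchanged. We only use this after modifying \eqref{corner} so that everything converges.

Finally, let $\varphi\in\CF_I$ and $z\notin\bar I$. Let $M_z(\varphi)$ be the norm of the bilinear form $T(\varphi,\cdot,\cdot)$ for the triangle spanned by $\partial I$ and $z$. If $\psi$ lives on an interval running from $z$ to an endpoint of $I$, then by definition
\begin{equation}\label{mult}
\|\psi*\varphi\|\le M_z(\varphi)\|\psi\|.
\end{equation}
If $\varphi$ involves only words of length at most $K$, then
\begin{equation}\label{haagerup}
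M_z(\varphi)\le(K+1)^2\|\varphi\|.
\end{equation}
To see this, fix the number of arrows of $\varphi$ going to each of its two corners, use $|\tr(ABC)|\le\|A\|_2\|B\|_2\|C\|_2$, and sum over the number of pairs at the third corner by Cauchy--Schwarz.

\section{The norm of the triangle form}\label{sec-norm}
In this section we prove Theorem \ref{norm}. Set
\[
c_s=\Big(\frac{s\sin\pi s}\pi\Big)^{1/2},\qquad G_0(x)=c_sx^{s-1},\qquad m(s)=\frac1s-\pi\cot\pi s,
\]
and note that $D=c_s^2\,m(s)$.

\subsection*{A Markov chain of geodesics}
For $a<z<b$ we have
\begin{equation}\label{identity}
\iint_{a<u<z<v<b}G_0(u-a)\,\frac{G_0(v-u)}{(v-u)^{2s}}\,G_0(b-v)\,du\,dv=G_0(b-a).
\end{equation}
Both sides transform in the same way under M\"obius maps, and for $(a,z,b)=(0,1,\infty)$ the claim is that $c_s^2s^{-1}\int_0^1u^{s-1}(1-u)^{-s}du=1$.

Think of $(x,y)\in(0,\infty)^2$ as the geodesic from $-x$ to $y$, and write $w=x+y$ and $\theta=y/w$. Consider the measure $\nu$ and the transition density $P$ given by
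\[
d\nu=\frac{G_0(w)^2}{w^{2s}}dx\,dy=c_s^2\frac{dw}wd\theta,\qquad
P=\frac{G_0(x'-x)\,G_0(y'-y)\,G_0(w')}{(w')^{2s}\,G_0(w)},
\]
where $x'>x$ and $y'>y$. A change of variables shows that $P$ is the probability density of
\[
w'=w/\varrho,\qquad\theta'=\varrho\theta+(1-\varrho)\beta,
\]
where $\varrho\sim\mathrm{Beta}(1-s,2s)$ and $\beta\sim\mathrm{Beta}(s,s)$ are independent. So $\log w$ is an increasing random walk with mean step $\frac{\Gamma'}{\Gamma}(1+s)-\frac{\Gamma'}{\Gamma}(1-s)=m(s)$.

\begin{lem}\label{chain}
For every $a>0$, each of the sets $\{w\le a<w'\}$ and $\{y\le a<y'\}$ has $\nu\otimes P$-measure $D$. If the initial value of $w$ tends to $0$, then the occupation measure of the chain converges vaguely to $\nu/D$, uniformly in the initial value of $\theta$.
\end{lem}

\begin{proof}
By \eqref{identity} the measure $\nu$ is invariant, so $\theta'$ is uniform when $\theta$ is. By scale invariance the two sets have measures $c_s^2\,\BE\log(w'/w)$ and $c_s^2\,\BE\log(y'/y)$, with $\theta$ uniform. Both are equal to $c_s^2m(s)$.

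The restriction of $\nu/D$ to $\{w>a\}$ is the occupation measure of the chain started from the corresponding entrance distribution. By the renewal theorem, the value of $w$ when our chain enters $\{w>a\}$ converges in law to its value under that distribution. Changing $\theta$ at the entrance time changes it at a later time by at most the ratio of the two values of $w$. On a compact set this is negligible when $a$ is small. The second claim follows, since the expected number of visits to a compact set is bounded.
\end{proof}

\begin{prop}\label{norm-lower}
We have $\|T\|\ge D^{-1/2}$.
\end{prop}

\begin{proof}
Let $\delta_x$ be the limit of $\big((x,\tau)+(x,-\tau)\big)/\sqrt2$ as $\tau\to0$. Then $\kappa(\delta_x,\delta_y)=|x-y|^{-2s}$, and a M\"obius map $h$ sends $\delta_x$ to $|h'(x)|^s\delta_{h(x)}$. Choose a continuous $\eta\ge0$ with compact support in $(0,\infty)$ such that
\begin{equation}\label{eta}
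\iint\eta(x)\eta(y)\,w^{-2s}G_0(w)\,dx\,dy=D.
\end{equation}
The functions $\eta_\epsilon(x)=\epsilon^{(s-1)/2}\eta(x/\epsilon)$ and $\eta^*_\epsilon(x)=x^{s-1}\eta_\epsilon(1/x)$ also satisfy \eqref{eta}. Consider, on the interval $(0,\infty)$, the vector
\[
\varphi_\epsilon=\sum_{k\ge2}\int_{x_1<\dots<x_k}\eta_\epsilon(x_1)\prod_{i<k}G_0(x_{i+1}-x_i)\;\eta^*_\epsilon(x_k)\;\delta_{x_1}\otimes\dots\otimes\delta_{x_k}\,dx.
\]
A M\"obius map sends it to a vector of the same form, the first and last factors transforming as densities of weight $(1-s)/2$. In particular it is invariant under $x\mapsto1/x$.

Let $Q_\epsilon(x,y)$ be the integral of
\[
\eta_\epsilon(x_1)\eta_\epsilon(y_1)\prod_{i\le k}(x_i+y_i)^{-2s}\prod_{i<k}G_0(x_{i+1}-x_i)G_0(y_{i+1}-y_i)
\]
over all increasing sequences, of any length, ending at $(x_k,y_k)=(x,y)$. Then $Q_\epsilon G_0(w)\,dx\,dy$ is the occupation measure of the chain started from a measure of mass $D$ on which $w=O(\epsilon)$. By Lemma \ref{chain},
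\begin{equation}\label{Q}
Q_\epsilon\longrightarrow w^{-2s}G_0(w)\quad\text{vaguely}.
\end{equation}
After rescaling, this yields $\|\varphi_\epsilon\|^2=\iint Q_{\epsilon^2}(x,y)\,\eta_1^*(x)\eta_1^*(y)\,dx\,dy\to D$.

Now place $\varphi_\epsilon$ on the three sides of a triangle, and keep only the terms of $T$ with a pair at every corner. Fix the outermost pair at each corner and integrate over the others. If the corner is at $0$ and the other vertices are at $\pm2$, then the adjacent intervals are parametrized by $\pm x/(1+x/2)$. Since this is tangent to $\pm x$ at $0$, the limit \eqref{Q} applies at each corner.

Put the vertices at $0,1,\infty$, and call the outermost pairs $(-x,y)$, $(u,v)$ and $(-x',y')$. We get that $\liminf T(\varphi_\epsilon,\varphi_\epsilon,\varphi_\epsilon)$ is at least
\[
\int_{\substack{0<x<x'\\0<y<u<1<v<y'}}\frac{G_0(w)}{w^{2s}}\,\frac{G_0(v-u)}{(v-u)^{2s}}\,\frac{G_0(w')}{(w')^{2s}}\;G_0(u-y)\,G_0(y'-v)\,G_0(x'-x).
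\]
Integrating over $u$ and $v$ by \eqref{identity} leaves $\nu\otimes P\{y<1<y'\}=D$. After truncating to words of bounded length, we conclude that $\|T\|\ge D/D^{3/2}$.
\end{proof}

\subsection*{Rows of test vectors}
We turn to the upper bound. Let $\varphi\in\CF_{(0,1/2)}$ be a finite positive combination of words which involves $\Omega$ and one-arrow words of both directions, normalized so that $M_\infty(\varphi)=1$. We call such a vector \emph{admissible}. By positivity and \eqref{haagerup}, it suffices to prove that $\|\varphi\|^2\ge D$ for all admissible $\varphi$.

Let $\bar\varphi$ be the image of $\varphi$ under $x\mapsto1-x$. Set $\psi_1=\varphi*\bar\varphi\in\CF_{(0,1)}$, and let $\psi_J\in\CF_{(0,J)}$ be the product of $J$ consecutive translates of $\psi_1$.

\begin{lem}\label{fan}
If $\limsup_J\|\psi_J\|^2\ge D$ for every admissible vector, then $\|\varphi\|^2\ge D$ for every admissible vector.
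\end{lem}

\begin{proof}
Let $h_\sigma$ be the translation by $\sigma$ along the geodesic from $0$ to $1/2$. By \eqref{haagerup}, the function $\log M_\infty(h_\sigma\varphi)$ is continuous and bounded above. Choose $\sigma_0$ maximizing $\log M_\infty(h_\sigma\varphi)-\epsilon\sigma^2$, and let $\varphi'$ be the admissible multiple of $h_{\sigma_0}\varphi$. Then $\|\varphi'\|\le\|\varphi\|$ and
\[
M_\infty(h_\sigma\varphi')\le e^{b\sigma+\epsilon\sigma^2}\quad\text{for all }\sigma,
\]
where $b=2\epsilon\sigma_0$. Since $\epsilon\sigma_0^2$ is bounded, $b$ tends to $0$ with $\epsilon$.

Build the row $\psi'_J$ associated to $\varphi'$ by adding its $2J$ factors from left to right. When adding the factor on $(\frac j2,\frac{j+1}2)$, apply \eqref{mult} with $z=0$. The perpendiculars from $0$ and from $\infty$ meet the geodesic over this interval at distance $d_j=\log(1+1/j)$ from each other. So the norm is multiplied by at most $M_\infty(h_{\pm d_j}\varphi')$, and the sign alternates because the factors are alternately reflected. Hence $\|\psi'_J\|\le e^{|b|+2\epsilon}\|\varphi\|$ for all $J$. Now let $J\to\infty$ and then $\epsilon\to0$.
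\end{proof}

Fix an admissible $\varphi$. Define an operator $\Phi$ on $\CF_{(-\infty,0)}$ by letting $\Phi\xi$ be the translate of $\xi*\psi_1$ by $-1$. Then $\langle\Phi\xi,\xi'\rangle=\langle\xi*\varphi,\xi'*\varphi\rangle$, so $\Phi$ is self-adjoint, $\Phi\ge0$ and $\|\Phi\|=1$. The sequence $f(j)=\langle\Phi^j\Omega,\Omega\rangle$ is non-increasing. For any two words $\xi,\xi'$ we have
\begin{equation}\label{compare}
\langle\Phi^j\xi,\xi'\rangle\asymp f(j)\quad\text{for large }j.
\end{equation}
For the upper bound, replace each arrow of $\xi$ and $\xi'$ by an additional copy of $\psi_1$ in which we choose a one-arrow word of the same direction. For the lower bound, pair these arrows with one-arrow words in the first and last few copies. Since words span a dense subspace and $\|\Phi\|=1$, it follows that $f$ does not decay exponentially.

We call the intervals $(j,j+1)$ \emph{blocks}, and place a copy of $\psi_1$ on each. A \emph{site} is a position in one of the finitely many words of $\psi_1$. Suppose that the site $\alpha$ is placed in block $0$, and that the site $\beta$ comes after it in block $j\ge0$. We define three matrices indexed by sites.
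\begin{itemize}
\item $G_{\alpha\beta}(j)$ is the total weight of all ways of choosing words in the intermediate blocks and pairing all arrows strictly between $\alpha$ and $\beta$, without crossings and without pairs inside a block. The weight is the product of the $\kappa$'s and of the coefficients of the words in blocks $1,\dots,j$.
\item $B_{\alpha\beta}(j)$ is the part of $G_{\alpha\beta}(j)$ in which there is no arrow between $\alpha$ and $\beta$.
\item $A_{\alpha\beta}(j)$ is $G_{\alpha\beta}(j)$ times the value of $\kappa$ on the two arrows, and $A(0)=0$.
\end{itemize}
By \eqref{kappa}, this value of $\kappa$ is positive and equal to $j^{-2s}(1+O(1/j))$ if the two sites have opposite directions, and vanishes otherwise.

For $j\ge1$, the entry $G_{\alpha\beta}(j)$ is a constant times $\langle\Phi^{j-1}\xi,\xi'\rangle$, where $\xi$ is what follows $\alpha$ in its word and $\xi'$ is the reflection of what precedes $\beta$. Using \eqref{compare}, Cauchy--Schwarz and $\Phi^{j}(1-\Phi)\le Cj^{-1}\Phi^{\lfloor j/2\rfloor}$, we get for large $j$
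\begin{equation}\label{regular}
G_{\alpha\beta}(j)\asymp f(j),\qquad|G_{\alpha\beta}(j+2)-G_{\alpha\beta}(j+1)|\le Cj^{-1}f(\lfloor j/2\rfloor).
\end{equation}
Write $\hat G(p)=\sum_je^{-pj}G(j)$, and similarly for other sequences. Looking at the partner of the first arrow after $\alpha$, we obtain the convolution equation $G=B+B*A*G$, that is
\begin{equation}\label{dyson}
\hat G=\hat B+Q\hat G,\qquad Q=\hat B\hat A.
\end{equation}
The sequence $B$ decays exponentially, because $\|\Phi\Omega\|\le1$ forces the coefficient of $\Omega$ in $\psi_1$ to be less than $1$. Thanks to the one-arrow words, all entries of $Q^2$ are positive.

Our next goal is to reduce \eqref{dyson} to a scalar equation. We write $\sum'$ for sums over ordered pairs of sites with opposite directions.

\begin{lem}\label{critical}
There are positive vectors $l,r$ with $\sum'l_\alpha r_\alpha l_\beta r_\beta=1$ such that, with $U(j)=\sum'l_\alpha G_{\alpha\beta}(j)r_\beta$, we have as $p\to0$
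\[
\hat G_{\alpha\beta}(p)\sim r_\alpha l_\beta\,\hat U(p)
\qquad\text{and}\qquad
\hat U(p)\sum_{j\ge1}(1-e^{-pj})j^{-2s}U(j)\longrightarrow1.
\]
Moreover $f(j)\le Cj^{s-1}$.
\end{lem}

\begin{proof}
For $p>0$ the series $\hat G=\sum_kQ^k\hat B$ converges, so $Q(p)$ has spectral radius less than $1$. Since $Q(p)$ is irreducible and increases as $p\to0$, the matrix $Q(0)$ is finite and has spectral radius at most $1$. In particular $\sum j^{-2s}f(j)<\infty$.

Suppose that this spectral radius is less than $1$. Fix a matrix $Q_1>Q(0)$ with the same property, and let $C_0=2\|(1-Q_1)^{-1}\hat B(0)\|$. Denote by $G_v,B_v,A_v$ the sums of our sequences against the submultiplicative weight $v(j)=e^{\delta\min(j,i)}$. For any $j_0$ we have
\[
G_v\le B_v+B_vA_vG_v,\qquad A_v\le e^{\delta j_0}\hat A(0)+Cj_0^{-2s}G_v.
\]
Take $j_0$ large and then $\delta_0$ small, independently of $i$. For $\delta\le\delta_0$, the bound $\|G_v\|\le2C_0$ implies that $B_vA_v\le Q_1$, and hence that $\|G_v\|\le C_0$. This holds at $\delta=0$, and so by continuity at $\delta=\delta_0$. Letting $i\to\infty$ we see that $f$ decays exponentially, a contradiction.

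Thus $Q(0)$ has positive left and right eigenvectors $l'$ and $r$ with eigenvalue $1$. Put $l=l'\hat B(0)$ and normalize as in the statement. By Perron--Frobenius, $\hat G=(1-Q)^{-1}\hat B$ is asymptotic to a scalar multiple of the matrix $(r_\alpha l_\beta)$, and the normalization identifies the scalar with $\hat U$.

From \eqref{dyson} we get $l'\big(Q(0)-Q(p)\big)\hat G(p)r=l'\hat B(p)r$, which tends to $lr$. Since $Q(0)\ge Q(p)$, it follows that
\[
\hat U(p)\Big(l\big(\hat A(0)-\hat A(p)\big)r+l'\big(\hat B(0)-\hat B(p)\big)\hat A(p)r\Big)\longrightarrow1.
\]
Let $\Psi(p)$ be the sum over $j$ in the statement. The first term in the parenthesis is comparable to $\Psi(p)$ and equal to $\Psi(p)+O(p)$. The second is non-negative and $O(p)$. So $\hat U\Psi$ is bounded. As $f$ is non-increasing we have $\hat U(1/j)\ge cjf(j)$ and $\Psi(1/j)\ge cj^{1-2s}f(j)$, whence $f(j)\le Cj^{s-1}$. Consequently $p\,\hat U(p)\to0$, and $\hat U\Psi\to1$.
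\end{proof}

\begin{lem}\label{liouville}
There is a sequence of integers $J\to\infty$ along which
\[
J^{1-s}G_{\alpha\beta}(\lfloor Jx\rfloor)\longrightarrow r_\alpha l_\beta\,G_0(x)
\]
locally uniformly on $(0,\infty)$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the set of locally uniform subsequential limits of $J^{1-s}U(\lfloor Jx\rfloor)$. By \eqref{regular} and Lemma \ref{critical}, it is non-empty, compact, and invariant under the dilations $u\mapsto a^{1-s}u(a\,\cdot)$. Its elements are bounded by $Cx^{s-1}$ and satisfy $\hat u\,\Psi_u=1$, where
\[
\hat u(p)=\int_0^\infty e^{-px}u(x)\,dx,\qquad\Psi_u(p)=\int_0^\infty(1-e^{-px})x^{-2s}u(x)\,dx.
\]
The function $G_0$ satisfies the same equation, by the choice of $c_s$. It suffices to show that $G_0\in\Lambda$, since Lemma \ref{critical} then identifies the Laplace transforms of all limits of the rescaled $G_{\alpha\beta}$.

For $u\in\Lambda$ and $v\in\BR$ set
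\[
h(v)=\hat u(e^v)/\hat G_0(e^v),\qquad q(v)=\Psi_u(e^v)/\Psi_{G_0}(e^v).
\]
These functions and their derivatives are uniformly bounded, and $hq=1$. Also,
\begin{equation}\label{fractional}
\Psi_u(p)=\int\big(\hat u(\zeta)-\hat u(p+\zeta)\big)\,d\mu(\zeta).
\end{equation}

Suppose first that $s>1/2$. Then \eqref{fractional} is the integral of $\hat u$ against the positive function $\big(\zeta^{2s-1}-(\zeta-p)_+^{2s-1}\big)/\Gamma(2s)$. So $q(0)$ is an average of $h$ with respect to an everywhere positive density. Let $a$ and $b$ be the minimum and maximum of $h(0)$ over $\Lambda$. Then $h$ and $q$ take values in $[a,b]$, which forces $ab=1$. If $h(0)=b$ then $q(0)=a$, so $h$ is identically $a$. Hence $a=b=1$ and $\Lambda=\{G_0\}$.

Suppose now that $s\le1/2$. Choose a dilation invariant probability measure on $\Lambda$, so that $h$ and $q$ become stationary processes. Differentiating \eqref{fractional} gives
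\[
sq(v)+q'(v)=\BE_\varrho\,(sh-h')(v-\log\varrho),\qquad\varrho\sim\mathrm{Beta}(1-s,2s).
\]
Thus $q$ is obtained from $h$ by the Fourier multiplier
\[
k(\omega)=\frac{s-i\omega}{s+i\omega}\,\BE\varrho^{-i\omega}=\frac{s-i\omega}{s+i\omega}\prod_{j\ge1}\frac{1-i\omega/(j+s)}{1-i\omega/(j-s)}.
\]
For $\omega>0$ the product has argument $\sum_j\big(\arctan\frac\omega{j-s}-\arctan\frac\omega{j+s}\big)$. Because $s\le1/2$, this lies between $0$ and $\arctan\frac\omega{1-s}\le\arctan\frac\omega s$. Hence $\arg k(\omega)\in(-\pi,0)$, and $\omega\operatorname{Im}k(\omega)<0$ for all $\omega\ne0$. If $\varsigma$ is the spectral measure of $h$, then stationarity gives
\[
0=\BE\big[(\log h)'(0)\big]=\BE\big[h'(0)q(0)\big]=\int\omega\operatorname{Im}k(\omega)\,d\varsigma(\omega).
\]
So $h$ is almost surely constant. Then $q=h$, both are equal to $1$, and $u=G_0$.
\end{proof}

\begin{lem}\label{disk}
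Along the sequence of Lemma \ref{liouville} we have $\liminf\|\psi_J\|^2\ge D$.
\end{lem}

\begin{proof}
Draw a second copy of $\psi_J$ on $(-J,0)$, reflected by $x\mapsto-x$, and identify $J$ with $-J$. Since $\psi_1$ is symmetric, we get a circle of $2J$ identical blocks. The number $\|\psi_J\|^2$ is a sum over the non-crossing pairings on this circle. A pair inside one half has weight $\kappa$. A \emph{bridge}, that is a pair formed by $(a,\tau)$ and the reflection of $(b,\tau')$, is weighted by the inner product of these two arrows in $\CH_{(0,J)}$. This vanishes unless $\tau\tau'>0$, and then it equals
\begin{equation}\label{bridge}
\rho^{-2s}\exp\Big(\frac{\tau(1-2b/J)+\tau'(1-2a/J)}\rho\Big)F\Big(\frac{\tau\tau'}{\rho^2}\Big),\qquad\rho=a+b-\frac{2ab}J.
\end{equation}

Fix a small $\delta>0$. If $\min(a,b)\le3\delta J$, then $(1-6\delta)(a+b)\le\rho\le a+b$ and
\[
\Big|\frac{1-2b/J}\rho-\frac1{a+b}\Big|=\frac{2b^2}{J\rho\,(a+b)}\le\frac4J,
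\]
and likewise with $a$ and $b$ exchanged. So \eqref{bridge} is at least $e^{-C/J}$ times the value of $\kappa$ across the point $0$. By symmetry, the same holds across the point $J$ if $\min(J-a,J-b)\le3\delta J$.

Give each bridge the coordinates $x=\lfloor a\rfloor/(J-\lfloor a\rfloor)$ and $y=\lfloor b\rfloor/(J-\lfloor b\rfloor)$, and set $w=x+y$. Keep only those pairings which have a last bridge with $w\le\delta$ and a first bridge with $w>1/\delta$. Call these two bridges and all those between them \emph{central}. There are $O(\delta J)$ other bridges, and the previous paragraph applies to each of them. So if we fix the $k$ central bridges and sum over everything else, we get at least $e^{-C\delta}$ times a product of $k$ factors \eqref{bridge} and of $2k$ entries of $G$, one for each gap between consecutive ends of central bridges.

Now apply Lemma \ref{liouville} and Fatou's lemma. Each end, with site $\alpha$, receives the factor $l_\alpha r_\alpha$ from its two gaps, so the sum over the sites of each bridge gives $1$. The powers of $J$ cancel. Rescaling $a$ and $b$ to $(0,1)$, we get that $\liminf\|\psi_J\|^2$ is at least
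\[
e^{-C\delta}\sum_k\int G_0(a_1+b_1)\prod_{i\le k}\rho_i^{-2s}\prod_{i<k}G_0(a_{i+1}-a_i)G_0(b_{i+1}-b_i)\;G_0(2-a_k-b_k),
\]
where $\rho_i=a_i+b_i-2a_ib_i$. At the cost of another factor $e^{-C\delta}$, we can replace the first and last factors by $G_0(\rho_1)$ and $G_0(\rho_k)$.

Substitute $a=x/(1+x)$ and $b=y/(1+y)$. All powers of $1+x_i$ and $1+y_i$ cancel, and the integrand becomes the density of $\nu\otimes P\otimes\dots\otimes P$. The domain consists of the paths with $w_1\le\delta<w_2$, stopped when $w$ first exceeds $1/\delta$. By Lemma \ref{chain} their total mass is $D$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norm}]
Lemmas \ref{fan} and \ref{disk} give $\|T\|\le D^{-1/2}$. The opposite inequality is Proposition \ref{norm-lower}.
\end{proof}

\section{Counting in random covers}
In this section we derive from Theorem \ref{norm} an upper and a lower bound for the number of curves in $X_n$.

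\subsection*{The upper bound}
The form $T$ is not Hilbert--Schmidt, so we first cut multicurves into pieces of bounded complexity. A \emph{partial multicurve} $\Gamma$ consists of a set $\CD$ of triangles, together with a family of disjoint normal closed curves and segments in the other triangles, the segments ending on sides of triangles of $\CD$. Its weight is
\[
\operatorname{wt}(\Gamma)=\prod_{\text{segments}}|W|^{-2s}\prod_{\text{closed curves}}\lambda(W)^{-2s}.
\]
We say that $\Gamma$ is \emph{$(\delta,K)$-tame} if $|\CD|\le\delta n$, it has at most $\delta n$ segments and no peripheral closed curves, and all its edge weights and run lengths are at most $K$.

\begin{lem}\label{cut}
Given $t,\delta>0$ there is $K$ such that the following holds in every cover of degree $n$. To each multicurve $\gamma$ with $\ell(\gamma)\le tn$ one can assign a $(\delta,K)$-tame partial multicurve $\Gamma$ with $\operatorname{wt}(\Gamma)\ge e^{-s\ell(\gamma)-\delta n}$, which has the same shears as $\gamma$ at all edges not adjacent to $\CD$.
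\end{lem}

\begin{proof}
Put $\delta'=\delta/12$ and $H_j=2^{2^j}$. For every $r\ge1$ we have
\[
\sum_j\min(1,6r/H_j)\log H_j\le C\log(1+r).
\]
Summing over the runs of $\gamma$ and using Lemma \ref{words}, we find some $H=H_j\ge12/\delta'$, bounded in terms of $t$ and $\delta$, with
\[
\sum_{\text{runs}}\min(1,6r/H)\le\delta'n/\log H.
\]
At each cusp of width $w\ge H$, mark at most $2w/H$ corners so that any $H$ consecutive corners contain a mark, and rotate the marks at random. Let $\CD$ be the set of triangles with a marked corner. Then $|\CD|\le\delta'n$, and each triangle lies in $\CD$ with probability at most $6/H$. So for some choice of marks, at most $\delta'n/\log H$ runs meet $\CD$.

From each such run, erase everything from its first to its last normal arc in $\CD$. This does not affect the shears away from $\CD$. What is left has at most $\delta'n/\log H$ segments, runs of length at most $H$, and edge weights $x_e$ with $\sum x_e\le CHtn$.

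Since $\sum_j2^j\#\{e: x_e>2^j\}\le2\sum x_e$, there is some $K_0=2^j$, bounded in terms of $t$ and $\delta$, with $K_0\,\#\{e:x_e>K_0\}\le\delta'n/\log H$. Add to $\CD$ the triangles adjacent to these edges and erase the arcs in them. Each such edge creates at most $4K_0$ endpoints. We end up with $|\CD|\le3\delta'n$ and at most $3\delta'n/\log H$ segments. The bound on the weight follows from Lemma \ref{words}.
\end{proof}

\begin{prop}\label{upper}
For all $t>0$ we have $\limsup\frac1n\log\BE N^+_{X_n}(tn)\le st-\log D(s)$.
\end{prop}

\begin{proof}
Fix $\epsilon,\delta\in(0,1)$ and let $K$ be as in Lemma \ref{cut}. To recover $\gamma$ from $\Gamma$ we need its shears at no more than $3\delta n$ edges, and their absolute values add up to at most $2tn$. Hence
\begin{equation}\label{reduce}
N^+_{X_n}(tn)\le e^{(st+o_\delta(1))n}\sum_{\Gamma\text{ tame}}\operatorname{wt}(\Gamma),
\end{equation}
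where $o_\delta(1)\to0$ as $\delta\to0$.

Let $\sS=\mat{\cosh\vartheta}{\sinh\vartheta}{\sinh\vartheta}{\cosh\vartheta}$ with $\vartheta>0$. Let $T_1$ be obtained from $T$ by restricting to words of length at most $K$ and applying $\pi(\sS)\oplus\pi(\sS)$ to every tensor factor. Then $T_1$ is Hilbert--Schmidt, and $\|T_1\|\le D^{-1/2}$ by Theorem \ref{norm}. With $y=(1,1)/\sqrt2$, consider the unit vector $e=(e_y\oplus e_y)/\sqrt2$, and set
\[
\xi=\sum_{k\le K}2^{-k}e^{\otimes k},\qquad T_2=T_1+\epsilon\,\xi\otimes\xi\otimes\xi.
\]
Note that $\|T_2\|\le D^{-1/2}+2\epsilon$.

Expand $Z_{T_2}$, letting $\CD$ be the set of triangles where the second summand is used. All terms are non-negative. By \eqref{trace}, a tame $\Gamma$ with $k$ segments contributes at least $\epsilon^{|\CD|}4^{-k}$ times its weight computed with $\sS\sL\sS$ and $\sS\sR\sS$ in place of $\sL$ and $\sR$.

If the coordinates of a positive vector $v$ differ by a factor of at most $K+1$, then $\sS v\le e^{(K+1)\vartheta}v$. By \eqref{ratio}, this applies to all vectors obtained from $\binom11$ by following a segment of $\Gamma$, and for the same reason to the Perron vectors along its closed curves. Since $\Gamma$ has at most $3Kn$ normal arcs, we can choose $\vartheta$, depending on $K$ and $\delta$, so that the weight drops by a factor of at most $e^{\delta n}$. Thus
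\[
\sum_{\Gamma\text{ tame}}\operatorname{wt}(\Gamma)\le(4e/\epsilon)^{\delta n}Z_{T_2}(X_n).
\]
Combine this with \eqref{reduce} and Lemma \ref{tensor}(2). Then let $\delta\to0$ and finally $\epsilon\to0$.
\end{proof}

\subsection*{The lower bound}
Note that $D<1$, because $D'(s)=\pi s\sin\pi s$ and $D(1)=1$. Fix $z$ with $1<z<D^{-1/2}$. We start by replacing $T$ with a finite dimensional tensor.

Partition a compact interval of $(0,\infty)$ into $d$ cells, and let $E\subset L^2(\mu)$ be the space of the corresponding step functions. Replace the multiplier of $\pi(\sL)$ by its infimum on each cell, and the kernel of $\pi(\sR)$ by its infimum on each product of cells. We get operators $A_\sL$ and $A_\sR$ on $E$. In the orthonormal basis given by the cells they are symmetric non-negative matrices, and on non-negative functions they are dominated by $\pi(\sL)$ and $\pi(\sR)$. This has two consequences.
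\begin{itemize}
\item Both have norm at most some $a<1$.
\item The product $A_W$ along a closed curve has spectral radius at most $\lambda(W)^{-2s}$. For a peripheral curve this is clear. Otherwise, pair a Perron vector of $A_W$ with the positive eigenfunction $e_y$ of $\pi(W)^*$, where $y$ is the Perron vector of the reversed product.
\end{itemize}

Define $T'$ like $T$, using $E\oplus E$, the corner operator $A_\sL\oplus A_\sR$, and words of length at most $K$. Its entries are non-negative. By Theorem \ref{norm}, the form $T$ takes a value larger than $z$ on some unit vectors which are non-negative, continuous, compactly supported, and involve only words of bounded length. So we can fix the cells and $K$ so that $\|T'\|>z$. We have
\begin{equation}\label{finite}
Z_{T'}=\sum_\gamma\operatorname{wt}'(\gamma),\qquad
\operatorname{wt}'(\gamma)=\prod_{\text{components}}(\tr A_W+\tr A_{W'})\le(2d)^{\#\gamma}e^{-s\ell(\gamma)}.
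\end{equation}
Here $\gamma$ runs over the normal multicurves with edge weights at most $K$, and $\#\gamma$ is the number of components.

Let $R=\lceil\log^2n\rceil$. We call such a $\gamma$ \emph{good} if $\#\gamma\le R$, and if it has no two disjoint segments of $R$ normal arcs which cross the same sequence of edges.

\begin{lem}\label{second}
With probability at least $n^{-C}$ we have $\sum_{\gamma\text{ good}}e^{-s\ell(\gamma)}\ge z^{2n}$, provided $n$ is large.
\end{lem}

\begin{proof}
Give every strand one of two colors, constant along components. By Lemma \ref{tensor}(3) this does not increase the norm of the tensor. Hence $\BE\sum_\gamma2^{\#\gamma}\operatorname{wt}'(\gamma)\le n^{O(1)}\|T'\|^{2n}$, and the multicurves with $\#\gamma>R$ contribute at most $n^{O(1)}2^{-R}\|T'\|^{2n}$ to $\BE Z_{T'}$.

Suppose next that $\gamma$ has disjoint segments $\alpha$ and $\beta$ of $R$ normal arcs crossing the same edges. The weight of $\gamma$ is a sum over labelings of its crossings with the edges by basis vectors of $E\oplus E$. Summing over the labels in the interior of $\alpha$ gives a factor of at most $a^R$. Now erase the interior of $\alpha$. The remaining labels give a term of the contraction in which $T'$ is replaced by the tensor with all entries $1$ on the first and last triangles of $\alpha$. This term is at least the product of the remaining factors.

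Each such term arises in only $n^{O(1)}$ ways. Indeed, once we know the two loose ends and where $\beta$ starts, we can follow $\beta$ and read off the edges crossed by $\alpha$. This determines the edge weights of $\gamma$, and there are $O(n)$ positions for $\alpha$ in $\gamma$. By Lemma \ref{tensor}(1), these multicurves contribute at most $n^{O(1)}a^R\|T'\|^{2n}$.

It follows that $Z^{\rm good}=\sum_{\gamma\text{ good}}\operatorname{wt}'(\gamma)$ has expectation at least $\frac12\|T'\|^{2n}$. On the other hand, Lemma \ref{tensor} gives
\[
\BE(Z^{\rm good})^2\le\BE Z_{T'}^2=\BE Z_{T'\otimes T'}\le n^{O(1)}\|T'\|^{4n}.
\]
By the Paley--Zygmund inequality, $Z^{\rm good}\ge\frac14\|T'\|^{2n}$ with probability at least $n^{-C}$. The claim follows from \eqref{finite}, because $(2d)^R=e^{o(n)}$.
\end{proof}

We now move these multicurves to a typical cover and make them connected. In order to deal with $\bX_n$ later, we also keep them away from the cusps.

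\begin{prop}\label{lower}
With high probability $\sum_\gamma e^{-s\ell(\gamma)}\ge z^{2n}e^{-o(n)}$, where $\gamma$ runs over the simple closed geodesics of $X_n$ which are disjoint from the closed $7$-horoballs.
\end{prop}

\begin{proof}
By Lemma \ref{second} and \eqref{maurey}, with high probability $X=X_n$ differs in at most $\sqrt n\log n$ gluings from a cover $X'$ satisfying the conclusion of Lemma \ref{second}. We also assume that $X$ is as in Lemma \ref{typical}. The two covers have the same triangles, and we index their edges by the sides of the black triangles.

We first choose a set $\CE$ of triangles to be avoided. Lift a cusp of $X$ of width $w$ to the point $\infty$ of the Farey tessellation. A geodesic meeting its $7$-horoball crosses one of the vertical rays starting at $jw/7+iw/14$, with $j$ an integer. These rays project into a bounded number of triangles. Collecting them over all cusps, we get a set $\CE_0$ of $O(\log^2n)$ triangles.

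Let $\CE_1$ be a maximal set of at most $n$ other triangles which has at most $\frac c2|\CE_1|$ edges to the complement of $\CE=\CE_0\cup\CE_1$, where $c$ is the expansion constant. Then $|\CE_1|\le6|\CE_0|/c$. By maximality, the dual graph with $\CE$ removed is still an expander, so it has diameter $O(\log n)$.

Let $\gamma$ be a good multicurve in $X'$. Among the triangles outside $\CE$, select those adjacent to $\CE$, those with a side glued differently in $X$ and $X'$, and one on each component of $\gamma$ not contained in $\CE$. Join them to a root by a breadth first tree $\CY$ in the dual graph of $X$ with $\CE$ removed. This tree has depth $O(\log n)$ and $O(\sqrt n\log^2n)$ vertices. Its triangles, glued along its edges, form a polygon.

Erase the part of $\gamma$ lying in the triangles of $\CY\cup\CE$. What is left is a family of $k=O(\sqrt n\log^2n)$ disjoint \emph{old} segments, which also lie in $X$ and end on the boundary of the polygon. Join their ends by disjoint \emph{new} paths in the polygon so as to get a single closed curve. To do so, repeatedly join two consecutive free ends which do not belong to the same path, and finally join the last two. We obtain a simple closed curve $\hat\gamma$ in $X$ avoiding $\CE$, which we take to be trivial if $k=0$. Each new path crosses $O(\log n)$ edges. By Lemma \ref{words}(1), applied with $H=3Kn$,
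\begin{equation}\label{length}
\ell_X(\hat\gamma)\le\ell_{X'}(\gamma)+O(k\log n)=\ell_{X'}(\gamma)+o(n).
\end{equation}

We claim that each isotopy class $\hat\gamma$ comes from only $e^{o(n)}$ good multicurves. In the dual graph, $\hat\gamma$ is a cyclic concatenation of $2k$ reduced paths, and its normal form is obtained by cyclic reduction. Draw the cancelled pairs of edges as disjoint chords of a circle. Innermost chords occur only at the $2k$ junctions. So the chords fall into $O(k)$ families, each of which matches two disjoint subpaths of our $2k$ paths.

A family involving a new path has $O(\log n)$ chords. A family involving only old segments has at most $R$ chords, because $\gamma$ is good. Hence the edge weights of $\gamma$ and of the normal form of $\hat\gamma$ agree outside a set of $O(\sqrt n\log^4n)$ edges. Since the edge weights of $\gamma$ are at most $K$, the claim follows.

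By \eqref{length} and the claim, the sum of $e^{-s\ell}$ over the classes $\hat\gamma$ is at least $z^{2n}e^{-o(n)}$. Since $z>1$, we can discard the $O(n)$ trivial and peripheral classes. The geodesic in any other class crosses the same triangles as its normal form. It therefore avoids $\CE$, and hence the $7$-horoballs.
\end{proof}

\section{Proof of the Main Theorem}
It remains to fill in the cusps and to take a Legendre transform. We need a consequence of a theorem of Brooks \cite{Brooks}: there is $h_0$ such that, if the $h_0$-horoballs of a finite area hyperbolic surface $X$ are embedded and disjoint, then outside of them the hyperbolic metric of the compactification is at least half that of $X$.

\begin{lem}\label{closed}
For every $\epsilon>0$, the following hold with high probability.
\begin{enumerate}
\item $N^+_{\bX_n}(L)\le N^+_{X_n}((1+\epsilon)L)$ for all $L$.
\item The simple closed geodesics of $X_n$ disjoint from the closed $7$-horoballs are essential and pairwise non-homotopic in $\bX_n$, and they are not longer there.
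\end{enumerate}
\end{lem}

\begin{proof}
Fix $r_0$ large and $r$ much larger. By Lemma \ref{typical} and Brooks' theorem, the balls of radius $r$ around the punctures are embedded and disjoint in $\bX_n$. Outside the balls of radius $r_0$, the Schwarz lemma shows that the metric of $X_n$ is at most $\coth(r_0/2)$ times that of $\bX_n$.

Take a multicurve of length $L$ in $\bX_n$ and push it slightly off the punctures. This gives a multicurve in $X_n$ which determines the original one. It meets the balls of radius $r_0$ in at most $L/r$ chords, and each chord can be homotoped in $X_n$ to at most half of the boundary circle. So its length in $X_n$ is at most $\coth(r_0/2)\,(1+\pi\sinh(r_0)/r)\,L$. This proves (1).

For (2), replace each $7$-horoball by a flat cone of radius $1$ and angle $7>2\pi$. The lengths and geodesic curvatures of the boundaries match, so we get a locally CAT(0) metric on $\bX_n$. Our curves are closed geodesics of this metric and hence essential. Two homotopic ones would bound a flat strip in the universal cover, which is impossible since they lie where the curvature is $-1$. The last claim is the Schwarz lemma.
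\end{proof}

We can now prove the two counting statements from the introduction.

\begin{proof}[Proof of the Main Theorem and of Theorem \ref{series}]
We have $D'/D=\pi^2/m$, and $m(s)=\sum_{j\ge1}2s/(j^2-s^2)$ increases from $0$ to $\infty$ on $(0,1)$. So the minimum defining $S(t)$ is attained at the unique $s\in(0,1)$ with $t=\pi^2/m(s)$, and $S'(t)=s$. In particular $S$ is strictly concave. For $s$ and $t$ related in this way,
\begin{equation}\label{legendre}
S(t')-st'\le-\log D(s),\quad\text{with equality only for }t'=t.
\end{equation}

Since $|\chi(Y_n)|=n-o(n)$ and $S$ is continuous, we may normalize by $n$. Fix such a pair $s,t$ and some $\epsilon>0$. By Lemma \ref{closed} we have the following, both for $X_n$ and for $\bX_n$, with high probability.
\begin{itemize}
\item[(a)] For any fixed $t'>0$, we have $N^+_{Y_n}(t'n)\le e^{(S(t')+\epsilon)n}$. This follows from Proposition \ref{upper} and Markov's inequality.
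\item[(b)] For some $t_1=t_1(s)$, the multicurves longer than $t_1n$ contribute at most $1$ to $\sum e^{-s\ell(\gamma)}$. This follows from \eqref{crude}.
\item[(c)] The simple closed geodesics contribute at least $e^{(-\log D(s)-\epsilon)n}$ to that sum. This follows from Proposition \ref{lower}.
\end{itemize}

Divide $[0,t_1]$ into finitely many short intervals and apply (a) at their endpoints. With (b) and \eqref{legendre}, we get that the sum over all multicurves is at most $e^{(-\log D(s)+3\epsilon)n}$. Together with (c), this proves Theorem \ref{series}.

The upper bound in the Main Theorem is (a). For the lower bound, fix $\delta>0$. By the strictness in \eqref{legendre}, the same subdivision shows that the multicurves with $|\ell(\gamma)-tn|>\delta n$ contribute at most $e^{(-\log D(s)-c)n}$, where $c>0$ depends only on $s$ and $\delta$. If $\epsilon<c$, then (c) implies that the simple closed geodesics with $|\ell(\gamma)-tn|\le\delta n$ contribute at least $\frac12e^{(-\log D(s)-\epsilon)n}$. Therefore
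\[
N_{Y_n}\big((t+\delta)n\big)\ge\tfrac12\,e^{(s(t-\delta)-\log D(s)-\epsilon)n}=\tfrac12\,e^{(S(t)-s\delta-\epsilon)n}.
\]
Since $t$ is arbitrary, $\delta$ and $\epsilon$ can be taken arbitrarily small, and $S$ is continuous, the Main Theorem follows.
\end{proof}

\end{document}
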